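\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{The $n^{4/3}$ Bound for Additive Spanners Is Tight,\\
and Stronger Lower Bounds Below It}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every $n$-vertex graph has an additive $6$-spanner with $O(n^{4/3})$ edges.
Abboud and Bodwin proved that additive stretch $\beta$ can require
$n^{4/3}/2^{O(\sqrt{\log n\log\beta})}$ edges, where the denominator comes from
Behrend's progression-free sets.

We show that this loss can be avoided: stretch $\beta$ requires
$\Omega(n^{4/3}/\beta^{O(1)})$ edges, and $\Omega(n^{4/3}/\beta^{O(1)})$ bits in any
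representation. Hence for every constant $\beta\ge 6$ the worst-case size of additive
$\beta$-spanners and $\beta$-emulators is $\Theta(n^{4/3})$. Moreover, the best
stretch at size $n^{4/3-\epsilon}$ is $n^{\Theta(\epsilon)}$, where the previous
lower bound was $n^{\Omega(\epsilon^2)}$.

At linear size, we raise the lower bound on the stretch of emulators from $n^{1/14}$
to $n^{0.129}$, and that of spanners from $n^{3/17}$ to $n^{1/5}$. Since linear-size
emulators with stretch $O(n^{0.191})$ always exist, linear-size spanners are
polynomially less accurate than linear-size emulators.
\end{abstract}

\section{Introduction}

Let $G$ be an undirected, unweighted graph on $n$ vertices. A representation of its
metric has \emph{additive stretch} $\beta$ if it supplies, for all $u,v$, an estimate
between $\dist_G(u,v)$ and $\dist_G(u,v)+\beta$. We consider three kinds.
\begin{description}
\item[Spanners.] The estimate is the distance in a subgraph $H$. The size $|H|$ is its
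number of edges.
\item[Emulators.] The estimate is the distance in an arbitrary weighted graph $H$ on $V(G)$.
\item[Distance Oracles.] The estimate is computed, in any amount of time, from a bit
string. The size is the length of the string.
\end{description}
The basic problem is to find the worst-case size as a function of $n$ and $\beta$.

\subsection{Constant Additive Stretch}

There are additive $2$-spanners of size $\tO(n^{3/2})$~\cite{ACIM}, $4$-spanners of size
$\tO(n^{7/5})$~\cite{Che}, $4$-emulators of size $\tO(n^{4/3})$~\cite{DHZ}, and
$6$-spanners of size $O(n^{4/3})$~\cite{BKMP}. Abboud and Bodwin~\cite{AB} showed that no
constant stretch gives an exponent below $4/3$. They start from a dense graph made of
unique shortest paths, which they obtain from Behrend's construction~\cite{Beh}. The
resulting bound is
\begin{equation}\label{eq:old}
n^{4/3}\big/\,2^{O(\sqrt{\log n\log\beta})}.
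\end{equation}
This leaves room for spanners of constant stretch that beat $n^{4/3}$ by more than any
power of $\log n$.

\subsection{Polynomial Additive Stretch}

Below the exponent $4/3$, the error must grow with the distance. Abboud, Bodwin, and
Pettie~\cite{ABP} determined how it grows at distances $n^{o(1)}$. Their hierarchy of
lower bounds matches the emulators of Thorup and Zwick~\cite{TZ}, and was later nearly
matched by spanners~\cite{TanZ}. They left the case of polynomial distances open.

In that case even the form of the tradeoff has been unknown. At size
$O(n^{4/3-\epsilon})$ there are spanners with stretch $O(n^{3\epsilon})$~\cite{BKMP},
whereas (\ref{eq:old}) forces only $n^{\Omega(\epsilon^2)}$. Most later work concerns
size $O(n)$; see \cite{Pet,BV,TanZ,Hop} for upper bounds and \cite{HP,LVWX,BH22,BHVWX}
for lower bounds. Figure~\ref{fig:summary} lists the current records at that size.

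\begin{figure}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}\hline
Quantity & Previous lower bound & \textbf{New} & Upper bound\\\hline
Size at constant stretch $\beta\ge6$ & $n^{4/3}/2^{O(\sqrt{\log n})}$ \cite{AB}
 & $\Omega(n^{4/3})$ & $O(n^{4/3})$ \cite{BKMP}\\
Stretch at size $n^{4/3-\epsilon}$ & $n^{\Omega(\epsilon^2)}$ \cite{AB}
 & $\tilde\Omega(n^{\epsilon/3})$ & $n^{O(\epsilon)}$ \cite{BKMP}\\
Stretch of $O(n)$-size emulators & $\Omega(n^{1/14})$ \cite{BHVWX}
 & $\Omega(n^{0.129})$ & $O(n^{0.191})$ \cite{Hop}\\
Stretch of $O(n)$-size spanners & $\Omega(n^{3/17})$ \cite{BHVWX}
 & $\Omega(n^{1/5})$ & $O(n^{0.403})$ \cite{TanZ}\\\hline
\end{tabular}
\caption{\label{fig:summary}The first two rows apply to both spanners and emulators.}
\end{figure}

\subsection{New Results}

\paragraph{A Tight Bound for Constant Stretch.}
Our main result, Theorem~\ref{thm:main}, replaces the denominator in (\ref{eq:old}) by
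a fixed power of $\beta$. Additive $\beta$-spanners require
\[
\Omega\big(n^{4/3}/\beta^{11/3}\big)\qquad\text{and also}\qquad
\Omega\big(n^{4/3}/(\beta^{3}\log^4 n)\big)
\]
edges. Emulators and distance oracles obey the same bounds with one more factor of $\beta$
in the denominator. Thus no constant stretch saves more than a constant factor over the
$6$-spanner, and a saving of $n^\epsilon$ costs stretch $n^{\Theta(\epsilon)}$.

Here is the idea. In a \emph{weighted} graph Behrend's sets are not needed. If a step
from $x$ to $c$ costs $|c-x|^2$, then straight lines are unique shortest paths. However,
subdividing such heavy edges creates too many vertices. We replace the edges leaving $x$
by a tree that reads the binary digits of $c$, most significant first. Digit $i$
contributes $2^i$ times a slope to $|c-x|^2$, which is still too much. We therefore reduce
the slope \emph{modulo} a number slightly larger than $2^i$. The tree now has constant
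weight per leaf. The discarded amounts cancel between consecutive steps of a straight
line, and for a constant fraction of all directions no other path profits from them.

\paragraph{Emulator Lower Bounds.}
Theorem~\ref{thm:emul} strengthens the bound for emulators to
$\tilde\Omega(n^{4/3}/\beta^3)$. By substituting the construction into itself, it also
shows that linear-size emulators need stretch $n^\alpha$ for every
$\alpha<2/(9+\sqrt{41})=0.1298\ldots$.

\paragraph{Separating Spanners from Emulators.}
Theorem~\ref{thm:linear} shows that linear-size spanners need stretch $\Omega(n^{1/5})$.
Hoppenworth~\cite{Hop} proved that, for every $\epsilon>0$, every graph has an emulator
with $O_\epsilon(n)$ edges and stretch $O(n^{1/(3+\sqrt5)+\epsilon})$. As
$1/(3+\sqrt5)<0.191$, the two objects have different exponents at linear size. To our
knowledge this was open.

\subsection{Related Work}

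We use the obstacle product of~\cite{AB}, Hesse's alternation product~\cite{Hes}, and the
recursive substitution of~\cite{ABP}. The use of convexity to get unique shortest paths,
with or without weights, follows Coppersmith and Elkin~\cite{CE}. Our trees are in the
spirit of Steiner shallow-light trees~\cite{ES}. Section~\ref{sec:emul} borrows from the
hopset lower bound of Bodwin and Hoppenworth~\cite{BH23} the idea of hard paths that
overlap briefly and are separated by threshold choices. Section~\ref{sec:linear} follows
the plan of~\cite{BH22,BHVWX}, which pairs an unlayered outer graph with an inner graph
having few ports. All the lower bound proofs below are self-contained.

For recent progress at very small distances see~\cite{CL}, and for distance preservers
see~\cite{CCTY}.

\subsection{Organization}

Section~\ref{sec:main} proves the main theorem, and Section~\ref{sec:emul} extends its
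construction to get the stronger bounds for emulators. Section~\ref{sec:linear}, on
linear-size spanners, can be read on its own. Section~\ref{sec:conclusion} says what
remains open.

\section{The Lower Bound Construction}\label{sec:main}

Fix a dimension $d\in\{2,3\}$ and a scale $m=2^k\ge2$. Intervals that index vertices
consist of integers.

\subsection{A Quadratic Made of Residues}

For $0\le i<k$ let $b_i=8(i+1)^2$ if $d=3$, and $b_i=4k$ if $d=2$. In both cases
$\sum_i1/b_i\le1/4$. Put
\[
G_i=64\,b_i2^i,\qquad R_i=b_iG_i,\qquad [t]_i=(t+\rho_i)\bmod R_i\ \in[0,R_i),
\]
where the $\rho_i$ are integer offsets. Call an integer $a\in[0,m)$ \emph{good} if
$G_i\le[2a]_i<R_i-G_i$ for all $i$. With uniformly random offsets, a given $a$ fails to be
good with probability at most $\sum_i2/b_i\le1/2$. We fix offsets for which at least $m/2$
integers are good.

For an integer $c$ write $c_i=2^i\floor{c/2^i}$ and $\delta_i=c_i-c_{i+1}\in\{0,2^i\}$.

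\begin{lemma}\label{lem:residue}
Let $a$ be good, $s\in\{1,-1\}$, and $c,z\in\Z$. Put $t_i=c_i+c_{i+1}-2z$ and
\[
\mathcal E=(c_k-z)^2+\sum_{i<k}s\,\delta_i\big([2a+st_i]_i-[2a]_i\big).
\]
Then $|\mathcal E-(c-z)^2|\le\frac34(c-z)^2$.
\end{lemma}

\begin{proof}
Let $r=|c-z|$. Since $\delta_it_i=(c_i-z)^2-(c_{i+1}-z)^2$, we have
$r^2=(c_k-z)^2+\sum_i\delta_it_i$. If $|t_i|\le G_i$ then, because $a$ is good, the $i$th
summand of $\mathcal E$ equals $\delta_it_i$.

Every other index satisfies $G_i<|t_i|<2r+3\cdot2^i\le2r+3G_i/64$, and therefore
$G_i<3r$ and $|t_i|<3r$. Its summand differs from $\delta_it_i$ by at most
\[
2^i(R_i+|t_i|)\le G_i(G_i+3r)/64\le 6rG_i/64 .
\]
As $G_{i+1}\ge2G_i$, these $G_i$ sum to at most $6r$. The total difference is at most
$36r^2/64$.
\end{proof}

\subsection{The Base Graph}

Given a real function $\phi$, called a \emph{potential}, the \emph{slack} of a walk from
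$u$ to $v$ is its length minus $\phi(v)-\phi(u)$. Slack is additive under concatenation.

\begin{definition}
A \emph{stage} is a positively weighted undirected graph containing two disjoint copies of
an integer lattice, its left and right \emph{layers}. Their vertices are \emph{terminals}.
A \emph{link} is a simple path, traversed in a specified direction, that joins two distinct
terminals and contains no other terminal. A potential on the terminals \emph{forces the
shift} $\tau$ if each left terminal $x$ has a link of slack $0$ to the right terminal
$x+\tau$, and all other links have slack at least $1/6$.
\end{definition}

Let $A\subseteq[0,m)^d$ consist of the vectors whose coordinates are all good, so
$|A|\ge(m/2)^d$.

\begin{lemma}\label{lem:base}
There are stages $S^-$ and $S^+$ over $\Z^d$, where the right layer of $S^-$ is the left
layer of $S^+$ (the \emph{middle} layer), with the following properties.
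\begin{enumerate}
\item They consist of internally disjoint trees, one rooted at each terminal of the two
outer layers, whose leaves are middle terminals. The weights are integers. Each tree has
total weight $O(m^3)$ if $d=3$, and $O(m^2\log^3m)$ if $d=2$.
\item Let $\xi=a+\eta$ with $a\in A$ and real $\eta\in[0,1/24]^d$. Some potential forces
the shift $a$ in both stages and has the form $2\xi\cdot x+\mathrm{const}$ on each outer
layer.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply $c_i$, $\delta_i$, and $[\cdot]_i$ to vectors coordinatewise. The
\emph{level-$i$ cube} of $c\in\Z^d$ is $c_i+[0,2^i)^d$. Let $\Lambda_i=2d\,2^iR_i$ for
$i<k$, let $\Lambda_k=5dm^2$, and let $\Lambda=\sum_{i\le k}\Lambda_i$.

Give an outer terminal $x$ the sign $s=1$ if it is on the left and $s=-1$ if it is on the
right. In the tree of $x$, the children of the root are the level-$k$ cubes with
$\|c_k-x\|_\infty\le2m$, and the children of a cube are its $2^d$ subcubes. A level-$0$
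cube $\{c\}$ is identified with the middle terminal $c$. The edge above the level-$i$ cube
of $c$ has weight
\[
\Lambda_k+|c_k-x|^2\quad\text{if }i=k,\qquad\quad
\Lambda_i+s\,\delta_i\cdot\big[s(c_i+c_{i+1}-2x)\big]_i\quad\text{if }i<k.
\]
This depends only on the root and the cube. For $i<k$ it lies between $\Lambda_i/2$ and
$3\Lambda_i/2$. The tree therefore weighs $O(m^2+\sum_{i<k}(m/2^i)^d\,4^ib_i^2)$, which
gives Part~1.

For Part 2 let $\gamma=\Lambda-|a|^2-2\eta\cdot a$. On roots and middle terminals define
\[
\phi(x)=2\xi\cdot x-s\gamma,\qquad
\phi(c)=2\xi\cdot c_k+\sum_{i<k}\delta_i\cdot([2a]_i+2\eta).
\]
The $i$th term of the sum lies between $0$ and $\Lambda_i/2$. Every link lies in a single
tree, so there are three cases.

\emph{Left to right.} The link joins a root $x$ and a leaf $c$. Let $z=x+sa$, which is a
leaf of the same tree, and let $t_i=c_i+c_{i+1}-2z$. Subtracting $s(\phi(c)-\phi(x))$ from
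the length gives the slack
\[
|c_k-z|^2+\sum_{i<k}s\,\delta_i\cdot\big([2a+st_i]_i-[2a]_i\big)-2s\,\eta\cdot(c-z).
\]
By Lemma~\ref{lem:residue}, a coordinate where $c$ and $z$ agree contributes $0$. A
coordinate where they differ by $r\ge1$ contributes at least $r^2/4-r/12\ge1/6$.

\emph{Right to left.} Since $\gamma\ge\Lambda-dm^2$, we have
$s(\phi(c)-\phi(x))\ge\gamma-4dm^2-\sum_{i<k}\Lambda_i/2\ge0$. So the slack is at least
the length of the link.

\emph{Leaf to leaf.} If the two leaves lie in the same level-$i$ cube, their level-$i$
terms in $\phi$ agree. Otherwise the link contains two level-$i$ edges. For $i<k$ these
weigh at least $\Lambda_i$ together, while the terms differ by at most $\Lambda_i/2$. For
$i=k$ they weigh at least $10dm^2$, while the terms $2\xi\cdot c_k$ differ by at most
$8dm^2$. The slack is thus at least $\Lambda_0/2$.
\end{proof}

\subsection{The Product Graph}

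\begin{definition}
A \emph{$(w,V,L)$-obstacle} is an unweighted graph $\mathcal O$ on at most $V$ vertices,
with disjoint sets of $w$ \emph{inputs} and $w$ \emph{outputs} (its \emph{ports}), and a
set $\Pi$ of $\Omega(w^2)$ input--output pairs, each at distance at most $L$.

Let $e\ge1$. Consider a weighted graph $H$ on $V(\mathcal O)$ in which each edge $uv$
weighs at least $\dist_{\mathcal O}(u,v)$. It \emph{serves} a pair $(u,v)$ if
$\dist_H(u,v)<\dist_{\mathcal O}(u,v)+e$. The set $\Pi$, and the obstacle, are
\emph{$e$-hard} if every such $H$ serves only $O(|H|)$ pairs of $\Pi$.
\end{definition}

For example, $K_{w,w}$ with all $w^2$ pairs is a $1$-hard $(w,2w,1)$-obstacle. The hidden
constants in the definition will depend only on the depth of the recursion in
Section~\ref{sec:emul}.

Take an $e$-hard $(w,V,L)$-obstacle $\mathcal O$ with $w\le|A|$, and an integer $\ell$.
Shrink $A$ to $w$ elements, and index both the inputs and the outputs by $A$. We build a
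graph $\mathcal G$ in two steps.

\paragraph{The Skeleton.}
Its layers are copies of $\Z^d\times\Z^d$. To apply a stage to one factor, take a separate
copy of the stage for each value of the other factor. A \emph{period} consists of four
consecutive stages:
\[
S^-\text{ on factor 2},\qquad S^-\text{ on factor 1},\qquad
S^+\text{ on factor 2},\qquad S^+\text{ on factor 1}.
\]
The terminals between the second and third stages are \emph{sites}. Concatenate $\ell$
periods. Then delete all terminals outside $[0,X)^{2d}$, where $X=4\ell m$, along with the
trees rooted at them.

Let $\xi=(a,b)+\eta$ with $a,b\in A$ and $\eta\in[0,1/24]^{2d}$. Add the potentials of
Lemma~\ref{lem:base} for the two factors, and adjust constants from one period to the
next. This gives a potential $\phi_\xi$ that forces the shift $(a,0)$ or $(0,b)$ in every
stage, and has the form $2\xi\cdot x+\mathrm{const}$ between periods. In this section we
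only use $\eta=0$.

\paragraph{Inserting the Obstacles.}
An edge at a site is a leaf edge of some tree. Label it with the left-to-right displacement
between the site and the root of that tree, a vector in $\Z^d$. The edges on one side of a
site have distinct labels. Discard those whose labels are not in $A$. Replace each site by
a copy of $\mathcal O$, attaching the left edge labeled $a$ to input $a$ and the right edge
labeled $b$ to output $b$. Finally, choose an integer $\sigma\ge12L+3\ell e$, and replace
each skeleton edge of weight $\omega$ by a path of $\sigma\omega$ unit edges. We call
these \emph{outer} edges. Each port meets at most one outer edge.

\medskip
A \emph{line} is specified by a first-layer terminal in $[0,X/2)^{2d}$ and a direction
$\xi$ with $(a,b)\in\Pi$. It follows the links of slack $0$ to the last layer, and crosses
each of its $\ell$ copies by a shortest path from input $a$ to output $b$. It never leaves
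the box, and different lines have different pairs of ends.

Given a walk, delete every maximal run of outer edges that ends at the vertex where it
began. The maximal runs of obstacle edges in the resulting walk are its \emph{visits}.

\begin{lemma}\label{lem:rigid}
Let $\pi$ be a line with pair $(a,b)$, and let $\rho=\dist_{\mathcal O}(a,b)$. Let $W$ be a
walk between the ends of $\pi$ with $|W|<|\pi|+\ell e/2$. Then $W$ has exactly $\ell$
visits $W_1,\dots,W_\ell$, the visit $W_j$ goes from input $a$ to output $b$ in the $j$th
copy of $\pi$, and $\sum_j(|W_j|-\rho)\le|W|-|\pi|$. In particular, $\pi$ is a shortest
path.
\end{lemma}

\begin{proof}
Extend $\sigma\phi_\xi$ to the ports by giving them the value of their site. Then add
$j\rho$ to every terminal or port that comes after exactly $j$ layers of obstacles, where
the outputs of a copy come after its layer and the inputs come before. For this potential
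$\pi$ has slack $0$, so $W$ has slack $|W|-|\pi|$.

Replace each maximal outer run of $W$ by a simple path within it, possibly empty. The slack
does not increase, and the walk is now a sequence of links and visits. Every visit has slack
at least $-L$. A visit of negative slack must go from an input to an output, by a pair
other than $(a,b)$. One of its two neighboring links then has a wrong label, and hence
positive slack. Charge the visit to that link.

Each link is charged at most twice. So a single link of positive slack would make the total
at least $\sigma/6-2L\ge\ell e/2$. Hence all links have slack $0$. Following them from the
start shows that they are the links of $\pi$, in order, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:hard}
Suppose that, for all $1\le t\le\ell$,
\begin{equation}\label{eq:overlap}
\text{only $O(\ell/t)$ lines cross $t$ given consecutive copies with a given pair $(a,b)$.}
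\end{equation}
Then the pairs of ends of the lines form an $(\ell e/2)$-hard set in $\mathcal G$.
\end{lemma}

\begin{proof}
Given $H$, fix a shortest path in $\mathcal G$ for each of its edges. Call the maximal runs
of obstacle edges on this path its \emph{pieces}. The first and last are \emph{end} pieces,
and the rest are \emph{interior}. For each line served by $H$, expand its shortest $H$-path
into a walk. By Lemma~\ref{lem:rigid}, at least $\ell/2$ visits of this walk are
\emph{short}, meaning of length less than $\rho+e$. It suffices to show that there are
$O(\ell|H|)$ short visits in total.

An interior piece lies between two maximal outer runs of the walk, and neither is closed.
So it is an entire visit. If an edge of $H$ has $t\ge1$ interior pieces, they determine $t$
consecutive copies and the pair of any line using that edge. By (\ref{eq:overlap}) these
pieces account for $t\cdot O(\ell/t)=O(\ell)$ visits.

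Every other visit is a concatenation of end pieces. For each copy $\mathcal O'$, let
$H_{\mathcal O'}$ have one edge for each end piece in $\mathcal O'$, with the same ends and
length. Then $\sum|H_{\mathcal O'}|\le2|H|$. A short visit of this kind shows that
$H_{\mathcal O'}$ serves its pair. There are $O(|H_{\mathcal O'}|)$ such pairs, and by
(\ref{eq:overlap}) each belongs to $O(\ell)$ lines through $\mathcal O'$.
\end{proof}

\begin{theorem}\label{thm:main} {\bf (Additive Stretch Lower Bounds)}
For $\beta\ge1$ let
\[
P(n,\beta)=\max\left\{\frac{n^{4/3}}{\beta^{14/3}},\ \frac{n^{4/3}}{\beta^{4}\log^4n}\right\}.
\]
In the worst case over $n$-vertex graphs, additive stretch $\beta$ requires
$\Omega(\beta P(n,\beta))$ edges in a spanner, $\Omega(P(n,\beta))$ edges in an emulator,
and $\Omega(P(n,\beta))$ bits in a distance oracle. The hidden constants are absolute.
\end{theorem}

\begin{proof}
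We may take $\beta$ to be an integer. Use $\mathcal O=K_{w,w}$ with $w=(m/2)^d$, and let
$\ell=2\beta+2$ and $\sigma=12+3\ell$. The number of lines is
$p=(X/2)^{2d}w^2=\Theta(\ell^{2d}m^{4d})$. Each line has $\ell$ biclique edges. Such an
edge determines the direction and one site of the line, so it lies on no other line. In
particular, (\ref{eq:overlap}) holds.

By Lemma~\ref{lem:rigid}, a spanner keeps at least $\ell-\beta$ biclique edges of each
line, so it has $\Omega(\beta p)$ edges. By Lemma~\ref{lem:hard}, an emulator has
$\Omega(p)$ edges.

For oracles we use the counting argument of~\cite{ADDJS,AB}. Choose any set of lines and
delete all their biclique edges. The ends of a line $\pi$ are now at distance $|\pi|$ if
$\pi$ was not chosen. If it was chosen, their distance exceeds $|\pi|+\beta$ by
Lemma~\ref{lem:rigid}. These $2^p$ graphs therefore need distinct bit strings.

It remains to count vertices. There are $O(\ell X^{2d})$ trees and copies. By
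Lemma~\ref{lem:base},
\begin{align*}
d=3:&\qquad |V(\mathcal G)|=O(\ell^8m^9), & p&=\Theta(\ell^6m^{12}),\\
d=2:&\qquad |V(\mathcal G)|=O(\ell^6m^6\log^3m), & p&=\Theta(\ell^4m^{8}).
\end{align*}
Choose the largest power of two $m$ for which the vertex bound is at most $n$, and pad with
isolated vertices. The two choices of $d$ give the two terms of $P(n,\beta)$. If even $m=2$
is too large, the corresponding claims are at most $O(n)$, and they follow by considering a
matching and its subgraphs.
\end{proof}

\section{Lower Bounds for Emulators}\label{sec:emul}

We make two changes to $\mathcal G$. First, we multiply the number of lines by $\ell$ while
preserving (\ref{eq:overlap}). Second, we gather their ends into few ports, so that the
result is again an obstacle. Both changes use the same device.

\subsection{Ladders}

A \emph{$(g,T,J)$-ladder} is a sequence of $J$ stages acting on one coordinate. Let
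$\Lambda=2gJ/T$. Stage $q\in[1,J]$ joins each left terminal $x$ to the right terminal $x$
with weight $\Lambda$, and to the right terminal $x+g$ with weight $\Lambda+g(2q-1)/T$.

Let $0\le\zeta\le J/T$. Give each layer the potential $2\zeta x+\mathrm{const}$, choosing
the constants so that the smaller of the two left-to-right slacks in each stage is $0$. The
larger one is then
\begin{equation}\label{eq:ladder}
(2g/T)\,\big|q-\tfrac12-T\zeta\big|,
\end{equation}
and the edge to $x+g$ is the better one exactly when $q-\frac12<T\zeta$. Since
$\Lambda\ge2g\zeta$, the potential never decreases from left to right. An edge traversed
from right to left therefore has slack at least $\Lambda$.

Taking $\zeta=v/T$ shows that in a $(1,T,J)$-ladder, for every integer $0\le v\le J$, the
distance from $x$ in the first layer to $x+v$ in the last layer is
\begin{equation}\label{eq:flight}
J\Lambda+v^2/T .
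\end{equation}

\subsection{A Recursive Construction}

\begin{lemma}\label{lem:amplify}
Given an $e$-hard $(w,V,L)$-obstacle and $\ell=16^r\ge16$, there is an $(\ell e/2)$-hard
$(w',V',L')$-obstacle with
\[
w'=\tilde\Theta(\ell^{5/2}w^2),\qquad
V'=\tO\big(\ell^5w^2(V+w(L+\ell e))\big),\qquad
L'=\tO\big(\ell w(L+\ell e)\big).
\]
The tildes hide powers of $\log(w\ell)$.
\end{lemma}

\begin{proof}
Use the product graph with $d=2$ and $m=\Theta(\sqrt w)$, but with $X=200(r+1)\ell m$. Let
$\sigma=O(L+\ell e)$ be a multiple of $8\ell$. All weights below are multiples of
$1/(8\ell)$, and the new edges are subdivided like the old ones.

\paragraph{More Lines.}
Allow every $\eta\in\mathbb R^4$ whose coordinates have the form
$\frac18\sum_{i=1}^r\epsilon_i4^{-i}$ with digits $\epsilon_i\in\{0,1\}$. There are $\ell$
such vectors, and they lie in $[0,1/24]^4$. After period $j\in[1,\ell]$ insert four
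$(g,g,gm)$-ladders, one for each coordinate. Here $g=8\cdot4^i$, where $16^i$ is the
largest power of $16$ dividing $j$.

For each coordinate $\zeta$ of $\xi$, the fractional part of $g\zeta$ is at most $1/3$. So
(\ref{eq:ladder}) is at least $1/3$, and $\phi_\xi$ extends to force a shift in every new
stage. The whole ladder shifts its coordinate by $g\floor{g\zeta}$, which reveals the first
$i$ digits of that coordinate of $\eta$. The values $g^2$, over all periods, sum to at most
$64(r+1)\ell$. Hence the lines stay in the box, and the new ladders weigh $\tO(\ell w)$ per
point of the box.

We verify (\ref{eq:overlap}). A line is determined by its direction and one site, which
settles $t=1$. For $t\ge2$ let $16^i\le t-1<16^{i+1}$. Between $t$ consecutive sites there
are ladders whose period number is divisible by $16^i$. Their shift can be computed from
$(a,b)$ and the two neighboring sites. This fixes $i$ digits of each coordinate of $\eta$
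and leaves $\ell/16^i=O(\ell/t)$ lines.

\paragraph{Fewer Ports.}
Write $x=(x_1,x_2)$ and $\xi=(\xi_1,\xi_2)$ for the two factors. A line from $x$ to $y$ with
direction $\xi$ will receive the input $(x_1,\xi_2)$ and the output $(\xi_1,y_2)$.

Let $T=8\ell$. For each $x_1\in[0,X)^2$ build two consecutive $(1,T,2X)$-ladders on
$[-X,X)^2$, one for each coordinate. The input $(x_1,\xi_2)$ is the integer point $-T\xi_2$
of their first layer. Join each point $x_2\in[0,X)^2$ of their last layer to the first-layer
terminal $(x_1,x_2)$ of the skeleton, by an edge of weight $8mX+(2X^2-|x_2|^2)/T$.

By (\ref{eq:flight}), applied to both coordinates with the sum of the two potentials, the
distance within this network from the input $(x_1,\xi_2)$ to the terminal $(x_1,x_2)$ is
\[
\mathrm{const}+\big(|x_2+T\xi_2|^2-|x_2|^2\big)/T=2\xi_2\cdot x_2+\mathrm{const}',
\]
where the constants do not depend on $x_2$. So $\phi_\xi$ extends to this input in such a
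way that all these shortest paths have slack $0$. A path through the network between two
distinct skeleton terminals has length at least $16mX$. Its slack is at least $8mX$.

Attach a second network of this kind to the last layer, with the two factors exchanged and
each coordinate $y$ reflected to $X-1-y$. The output $(\xi_1,y_2)$ is then at distance
$\mathrm{const}-2\xi_1\cdot y_1$ from each terminal $(y_1,y_2)$. Extend every line to its
input and output by shortest paths in the networks.

The proof of Lemma~\ref{lem:rigid} needs one addition. A walk from the input of a line to
its output now begins and ends with network paths, which have nonnegative slack. If its
slack is below $\ell e/2$, the same charging shows that all links in between have slack $0$.
The walk thus enters the skeleton at some $(x_1,x_2')$ and undergoes the same total shift as
the line. It must leave at a terminal with second factor $y_2$, so $x_2'=x_2$.
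Lemma~\ref{lem:rigid} therefore still holds, and so does Lemma~\ref{lem:hard}. For the same
reason, a line is determined by its input and output.

\paragraph{Counting.}
There are $w'=X^2w\sqrt\ell$ inputs, as many outputs, and $(X/2)^4|\Pi|\ell=\Omega(w'^2)$
lines. The networks weigh $\tO(\ell w)$ per point of the box. Hence
$V'=X^4\cdot\tO(\ell V+\sigma\ell w)$ and $L'=\tO(\sigma\ell w)$. Substituting
$X=\tilde\Theta(\ell\sqrt w)$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:emul} {\bf (Emulator Lower Bounds)}
Additive $\beta$-emulators require $\tilde\Omega(n^{4/3}/\beta^3)$ edges in the worst case.
Furthermore, for every $\alpha<2/(9+\sqrt{41})$ there is a $\delta>0$ such that additive
$n^\alpha$-emulators require $\Omega(n^{1+\delta})$ edges in the worst case.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:amplify} to $K_{w,w}$ with $2\beta<\ell=O(\beta)$. The resulting graph
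has $\tO(\beta^6w^3)$ vertices, and its emulators need $\tilde\Omega(\beta^5w^4)$ edges.
Choosing $w$ as large as possible gives the first claim, which is trivial when
$n=\tO(\beta^6)$.

For the second claim, start from $K_{w_0,w_0}$ and put $\mu=w_{-1}=\sqrt{w_0}$. Apply the
lemma a constant number of times, using $\ell_i=\Theta(w_i/w_{i-1})$ to pass from obstacle
$i$ to obstacle $i+1$. By induction,
\[
e_i=\Theta(w_{i-1}/\mu),\quad V_i=\tO(w_i^2/\mu),\quad L_i=\tO(w_i/\mu),\quad
w_{i+1}=\tilde\Theta\big(w_i^{9/2}w_{i-1}^{-5/2}\big).
\]
Indeed, $L_i+\ell_ie_i=\tO(w_i/\mu)$, so $V_{i+1}=\tO(\ell_i^5w_i^4/\mu)$ and
$L_{i+1}=\tO(\ell_iw_i^2/\mu)$.

It follows that $w_i=\tilde\Theta(w_0^{p_i})$, where $p_{-1}=1/2$, $p_0=1$, and
$2p_{i+1}=9p_i-5p_{i-1}$. The ratios $p_i/p_{i-1}$ increase from $2$ to $(9+\sqrt{41})/4$.
Obstacle $i$, padded to $n=\tilde\Theta(w_0^{2p_i-1/2})$ vertices, forces
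$\Omega(w_i^2)=\tilde\Omega(n\sqrt{w_0})$ edges at any stretch below
$e_i=\tilde\Theta(w_0^{p_{i-1}-1/2})$. Finally, $(p_{i-1}-\frac12)/(2p_i-\frac12)$ tends to
$2/(9+\sqrt{41})$.
\end{proof}

\section{Lower Bounds for Linear-Size Spanners}\label{sec:linear}

The inner graph of~\cite{BHVWX} has $V$ vertices and $O(V^{1/4})$ ports, and sparsifying it
costs a constant error per crossing. We construct one with the same order of ports in which
the error is $\Omega(V^{1/8})$. We then place it in an outer graph that has a product
structure although only two of its coordinates are unbounded.

The notation starts afresh. Fix a large integer $C$ and let the integer $e$ tend to
infinity. Hidden constants may depend on $C$.

\subsection{The Inner Graph}

\begin{lemma}\label{lem:inner}
There are integers $E=\Theta(e)$ and $Y=\Theta(e^2)$, and an unweighted graph $I$ with
$V=\Theta(e^8)$ vertices. It has inputs indexed by some of the pairs $(a,r)\in[0,E)^2$,
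outputs indexed by $y\in[0,Y)$, and a nonempty set $\Pi$ of input--output pairs. For some
real function $f$ with $|f|=O(e^4)$, the following hold.
\begin{enumerate}
\item For every input and output, $\dist_I((a,r),y)\ge eay+f(a,r)$.
\item For every pair in $\Pi$, $\dist_I((a,r),y)\le eay+f(a,r)+3$.
\item For every subgraph $H$, all but at most $32|H||\Pi|/(CV)$ pairs in $\Pi$ satisfy
$\dist_H((a,r),y)\ge eay+f(a,r)+\Omega(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph is a dense two-dimensional grid cut into $e$ slabs. At each cut, long paths pull
nearby parallel lines apart.

\paragraph{Labels.}
For $j\in[1,C]$ let $z_j=2C^2-j^2$ and $v_j=(j,z_j)$. Let $\lambda_{j,s}$ be the linear form
with $\lambda_{j,s}(1,0)=s$ and $\lambda_{j,s}(v_j)=1$. At $s=2j/(2C^2+j^2)$ it equals
$(2jx+z)/(2C^2+j^2)$, and its value on $v_i$ is $1-(i-j)^2/(2C^2+j^2)$. By continuity there
are $c\in(0,1)$ and open real intervals $J_j\subset(0,1)$, depending only on $C$, such that
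for $s\in J_j$,
\[
0\le\lambda_{j,s}(v_i)\le1-c\quad(i\ne j),\qquad 0\le\lambda_{j,s}(0,1)\le1/C^2 .
\]
Let $E=Me$, where $M\ge2$ is a sufficiently large integer constant. For each $j$ and each
$z\in[0,z_j)$ choose a block of $e$ consecutive integers inside $E\cdot J_j$, with all blocks
disjoint. The members of this block are the \emph{labels of type} $(j,z)$.

\paragraph{The Graph.}
Let $Z=Ke^3$, where the constant $K$ is a sufficiently large multiple of $\prod_jz_j$. Let
$B=eE$, let $h$ be minimal such that $X=2^hB\ge e(Z+2E^3)$, and let $Y=2X/B$. Below, an edge
of a stated length means a path with that many unit edges.
\begin{description}
\item[Slabs.] There are $e$ slabs. Each has vertex set $[0,2X)\times[0,Z+2C^2)$ and all
edges of the form $\{p,p+v_j\}$.
\item[Arms.] Let $a$ be a label of type $(j,z)$, and let $x\equiv a\pmod e$ with
$0\le x<2X-2aE^2$. An \emph{arm} labeled $a$, of length $2E^3+Ea^2$, joins $(x,z+Z)$ in each
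slab to $(x+2aE^2,z)$ in the next one. For the last slab write $x+2aE^2=By+\delta$ with
$0\le\delta<B$. There the arm ends at output $y$ instead, and is shorter by
$\floor{a\delta/E}$.
\item[Input Trees.] For each label $a$ of type $(j,z)$ and each $r\in[0,E)$, the input
$(a,r)$ is the root of a complete binary tree of height $h$. Its $k$th leaf, for
$0\le k<2^h$, is the vertex $((a\bmod e)+er+Bk,\,z)$ of the first slab. The edge above a
child of height $i$ has length $2^iB$ for a left child and $2^i(B+ae)$ for a right child.
The $k$th leaf thus has depth $(2^h-1)B+aek$.
\end{description}
The slabs have at most $4eXZ$ vertices. The arms have $O(e^4X)$ vertices, with a constant
independent of $K$. The trees and outputs have $O(e^6\log e)$. For large $K$ and $e$ we
obtain $V\le8eXZ$ and $V=\Theta(e^8)$.

A \emph{line} starts at an input $(a,r)$, with $a$ of type $(j,z)$, and descends to a leaf.
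In each slab it takes $Z/z_j$ steps along $v_j$, which form a \emph{segment}, and then it
takes the arm labeled $a$. This arm exists because $e$ divides both $Z/z_j$ and $E$, and
because the total horizontal displacement is at most $X$. The lines from one input are
translates by multiples of $B$, so they reach distinct outputs. Let $\Pi$ consist of the ends
of the lines. Then $|\Pi|=X\sum_jz_j\ge XC^3$.

The segments are edge-disjoint. Indeed, an edge of a segment determines $j$ and the starting
point $(x,z)$ of the segment. These determine the label, and then the line.

\paragraph{The Potential.}
Fix an input $(a,r)$ with $a$ of type $(j,z)$. Put $\lambda=\lambda_{j,a/E}$ and
$\gamma=2E^3-Ea^2+\lambda(0,Z)$. Give the point $p$ of slab $t$ the potential
$\lambda(p)+t\gamma$. Give output $y$ the potential
$\lambda(By,0)+(e+1)\gamma=eay+(e+1)\gamma$. The $k$th leaf of $(a,r)$ has potential
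$aek+\mathrm{const}$, so we can give this input a potential for which all its root-to-leaf
paths have slack $0$. The potential difference from the input to $y$ then has the form
$eay+f(a,r)$ with $|f|=O(e^4)$.

A simple path from this input to an output begins with a root-to-leaf path. The rest consists
of parts of the following kinds.
\begin{itemize}
\item A slab edge has slack $0$ if it is a step by $+v_j$, and at least $c$ otherwise.
\item A forward arm labeled $a'$ between slabs has slack $E(a'-a)^2$.
\item A forward arm labeled $a'$ into an output has slack $E(a'-a)^2-(a'-a)\delta/E$ plus a
number between $0$ and $3$. As $\delta/E<e\le E/2$, this is at least $E/2$ when $a'\ne a$.
\item The potential increases along every forward arm, so a backward arm has slack at least
its length, which exceeds $E^3$.
\item A path in any input tree between leaves $k\ne k'$ has length at least $2B|k-k'|$. The
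potential changes by at most $B|k-k'|$, so the slack is at least $B$.
\end{itemize}
All these slacks are nonnegative, and a line has slack at most $3$. This proves Parts 1
and~2.

Now suppose the path has slack less than $ce/(3C)$. After its first leaf it uses only slab
edges and forward arms labeled $a$. It therefore crosses each slab once, from some $(x,z)$ to
some $(x',z+Z)$ with $x\equiv x'\pmod e$. If $x'\ne x+jZ/z_j$, then the linear form
$(p_1,p_2)\mapsto p_1-jp_2/z_j$ changes by at least $e$ in absolute value. This form vanishes
on $v_j$ and has absolute value at most $3C$ on every $v_i$. The slack would thus be at least
$ce/(3C)$, a contradiction. So the path enters and leaves each slab exactly where the line
with the same ends does. It pays slack at least $c$ for each segment of that line which it
does not contain.

Consequently a pair in $\Pi$ satisfies the inequality of Part 3 unless $H$ contains at least
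$e/2$ entire segments of its line. Each segment has at least $Z/(2C^2)$ edges. The number of
exceptions is therefore at most $4C^2|H|/(eZ)\le32|H||\Pi|/(CV)$.
\end{proof}

\subsection{The Outer Graph}

Let $Q=3EY$, $D=3QE=\Theta(e^4)$, $U=100D^2$, and $\ell=e^5$. We encode an input $(a,r)$ and
an output $y$ by the number
\[
\theta=\theta_0+\theta_1+\theta_2\in[0,D),\qquad
\theta_0=r,\quad\theta_1=3Ey,\quad\theta_2=3Qa .
\]
Note that $\theta_0+\theta_1<Q$. The outer graph adds $\theta$ to a counter in two steps, with
carries. One step depends only on the input, and the other only on the output.

Its vertices are integer tuples $(x_0,x_1,x_2,z)$ with $E\mid x_1$, $Q\mid x_2$,
$0\le x_0<2\ell D$, and $0\le z<6\ell U$. They come in two disjoint classes:
\begin{align*}
\text{\emph{junctions}:}&\qquad 0\le x_0-x_1<E, \qquad\ \ 0\le x_1-x_2<2Q;\\
\text{\emph{sites}:}&\qquad 0\le x_0-x_1<2E, \qquad 0\le x_1-x_2<Q.
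\end{align*}
For each input, an \emph{in-edge} leads from each junction to a site. For each output, an
\emph{out-edge} leads from each site to a junction. They add, respectively, the vectors
\begin{align*}
&(\theta_0+\theta_2,\ \theta_2,\ \theta_2+\kappa,\ U-\theta_0^2-\theta_2^2-2\theta_2\kappa),
&&\kappa\in\{0,Q\},\\
&(\theta_1,\ \theta_1+\kappa,\ 0,\ U-\theta_1^2-2\theta_1\kappa), &&\kappa\in\{0,E\}.
\end{align*}
In each case exactly one carry $\kappa$ satisfies the inequalities of the target class, and we
use that one. Edges leaving the range of $x_0$ or $z$ are omitted. The edges are undirected;
we call the direction just described \emph{forward}.

A \emph{move} is a two-edge walk between junctions. It is \emph{regular} if both edges are
traversed forward. A regular move has a code $\theta$, and it increases $x_0$ by $\theta$. A
\emph{start} is a junction with $x_0<\ell D$, $z<3\ell U$, and $x_1-x_2<Q$. There are
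$N=3\ell^2DU=\Theta(e^{22})$ starts, $8N$ junctions, and $8N$ sites. For each start and each
pair in $\Pi$, a \emph{route} makes $\ell$ regular moves with the code of that pair. Routes
stay in range.

\begin{lemma}\label{lem:outer}
At most $\ell$ routes cross a given site with a given pair. Suppose a walk between the ends of
a route has $k$ moves, of which $i$ are irregular. Then $i\le2(k-\ell)$, and if $k=\ell$ the
walk is the route.
\end{lemma}

\begin{proof}
Given the pair and the index $t\le\ell$, the $t$th site of a route determines the initial
value of $x_0$. This determines the initial $x_1$ and $x_2$, all the carries, and finally the
initial $z$. The first claim follows.

Let $\theta$ be the code of the route and put
$\Psi=z+2(\theta_0x_0+\theta_1x_1+\theta_2x_2)$. Consider an edge whose own digits are
$\theta_j+\Delta_j$. Expanding shows that a forward in-edge or out-edge increases $\Psi$ by,
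respectively,
\[
\psi_1-\Delta_0^2-\Delta_2\big(\Delta_2+2(\kappa-\theta_0-\theta_1)\big),\qquad
\psi_2-\Delta_1\big(\Delta_1+2(\kappa-\theta_0)\big),
\]
where $\psi_1=U+\theta_0^2+\theta_2^2+2(\theta_0+\theta_1)\theta_2$ and
$\psi_2=U+\theta_1^2+2\theta_0\theta_1$. In the first expression $3Q\mid\Delta_2$ and
$|\kappa-\theta_0-\theta_1|\le Q$. In the second, $3E\mid\Delta_1$ and
$|\kappa-\theta_0|\le E$. So a regular move increases $\Psi$ by at most
$\psi=\psi_1+\psi_2$, with equality exactly when its code is $\theta$.

Both expressions lie between $0.9U$ and $1.1U$. An irregular move therefore increases $\Psi$
by at most $0.2U\le\psi/2$. Hence $\ell\psi\le(k-i/2)\psi$, and $k=\ell$ forces every move to
be regular with code $\theta$.
\end{proof}

\subsection{Stretch Analysis}

\begin{theorem}\label{thm:linear} {\bf (Linear-Size Spanner Lower Bound)}
For every constant $C_0$ there are infinitely many $n$ and $n$-vertex graphs in which every
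subgraph with at most $C_0n$ edges has additive stretch $\Omega(n^{1/5})$.
\end{theorem}

\begin{proof}
Take $C\ge1024C_0$. The distances between ports of $I$ vary, so we must stop a path from
gaining by using the wrong ports. We do this by making the length of a move convex in its
code.

Let $F$ be the continuous function on $[0,D]$ with $F(0)=0$ and slope $ea/(3E)$ between $3Qa$
and $3Q(a+1)$. It is convex, its slopes lie between $0$ and $e$, and $F=O(e^5)$. For the code
$\theta$ of $((a,r),y)$ we have $F(\theta)=F(r+3Qa)+eay$.

Replace each site by a copy of $I$. Let $\beta=\floor{\epsilon e^6}$ for a small constant
$\epsilon>0$. An out-edge becomes a path of length $\beta$ from its output. An in-edge becomes
a path of length $\beta+\floor{F(r+3Qa)-f(a,r)}$ to its input $(a,r)$. The outer graph has
$O(Ne^2)$ edges. So for small enough $\epsilon$ the final graph has $n\le16NV$ vertices, and
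$n=\Theta(e^{30})$.

Let $H$ be a subgraph with at most $C_0n$ edges. Say that a pair of $\Pi$ is \emph{damaged} in
a copy of $I$ if it satisfies the inequality of Lemma~\ref{lem:inner}(3) there. Summed over all
copies, the number of undamaged pairs is at most
\[
32C_0n|\Pi|/(CV)\le N|\Pi|/2 .
\]
Each is used by at most $\ell$ of the $N|\Pi|$ routes. Hence the pair of some route is damaged
in at least $\ell/2$ of its copies. Let $\theta$ be the code of this route, and put
$\rho=2\beta+F(\theta)$. By Lemma~\ref{lem:inner}(2), the ends of the route are at distance at
most $\ell(\rho+3)$ in the full graph.

A simple path in $H$ between these ends projects to an outer walk with $k\ge\ell$ moves. If
$k=\ell$, the walk is the route. The path then has length at least
$\ell(\rho-1)+\Omega(\ell e)$.

Suppose $k>\ell$, and let $s\in[0,e]$ be a subgradient of $F$ at $\theta$. By
Lemma~\ref{lem:inner}(1), a regular move with code $\theta'$ has length at least
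\[
2\beta+F(\theta')-1\ \ge\ \rho-1+s(\theta'-\theta).
\]
An irregular move has length at least $2\beta-O(e^5)$, and changes $x_0$ by some $\theta'$ with
$|\theta'|\le D$. So its length obeys the same lower bound up to an additive $O(e^5)$. The
values $\theta'$ sum to $\ell\theta$, and at most $2(k-\ell)$ moves are irregular. The path
therefore has length at least
\[
k(\rho-1)-(k-\ell)s\theta-(k-\ell)\,O(e^5)\ \ge\ \ell(\rho-1)+\beta .
\]
In both cases the stretch is at least $\Omega(e^6)-4\ell=\Omega(e^6)=\Omega(n^{1/5})$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For every constant $\beta\ge6$, additive spanners and emulators have worst-case size
$\Theta(n^{4/3})$. Below this size, the exponent of the stretch is proportional to the saving
in the exponent of the size, up to constant factors. At linear size, spanners need polynomially
more stretch than emulators.

We have not found the exact power of $\beta$ in the tradeoff. At linear size, the exponent of
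the stretch lies between $0.129$ and $0.191$ for emulators, and between $0.2$ and $0.403$ for
spanners. For oracles with $\tO(n)$ bits, Theorem~\ref{thm:main} gives stretch
$\tilde\Omega(n^{1/12})$, and we do not know whether Theorem~\ref{thm:emul} extends to them.
Finally, our hard pairs are polynomially far apart even when $\beta$ is constant. Our results
therefore do not remove the $n^{o(1)}$ factors from the bounds of~\cite{ABP}, where the
permitted error grows with the distance.

\end{document}
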